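# Nagata's conjecture for K3 surfaces: three or more points in every degree, and one point in degrees divisible by four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(X,L)$ be a very general primitively polarized complex K3 surface. We prove that the Seshadri constant of $L$ at $r$ very general points equals $\sqrt{L^2/r}$ for all $r\ge 3$ in every degree, and for $r=2$ in all but three degrees. If $4\mid L^2$, we prove this for all $r\geq 1$. In particular, the Seshadri constant at a very general point of a very general K3 surface of degree $4e$ is $2\sqrt e$. The proof degenerates even theta functions to Laurent polynomials supported in a triangle with a freely varying real shear.

## 1. Introduction

For an ample line bundle $L$ on a smooth complex projective surface $X$, put
$$\varepsilon(L;x_1,\dots,x_r)=\inf_C\frac{L\cdot C}{\sum_i \operatorname{mult}_{x_i}C}.$$
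Write $\varepsilon(L;r)$ for its value at $r$ very general points, and $\varepsilon(L)=\inf_x\varepsilon(L;x)$. One always has $\varepsilon(L;r)\le\sqrt{L^2/r}$, and the constant is called *maximal* when equality holds. Nagata's conjecture asserts maximality for $\mathbb P^2$ and $r\ge 10$. On a very general K3 surface, the conjecture of De Volder and Laface [DL] predicts maximality for every $r\ge1$.

### Previous results

- Bauer [Ba] computed $\varepsilon(L)$ for quartics. Galati and Knutsen [GK] computed it for K3 surfaces of degrees 6 and 8.
- Knutsen [K] proved $\varepsilon(L)=\sqrt{L^2}$ for K3 surfaces with $\operatorname{Pic}X=\mathbb ZL$ and $L^2$ a square.
- In 2026 OpenAI proved Nagata's conjecture [O1], and maximality on every polarized surface for $r\gg0$ [O2]. Tevelev [T] proved a valuative version for the plane. By the product inequality of [RR], Knutsen's theorem then gives maximality in square degrees for $r=4$ and $r\ge9$.
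- Bruce [Br] obtained explicit thresholds. For a general K3 surface her theorem gives maximality for $r\ge L^2$.
- Rollenske [R] proved $\varepsilon(L;1)=\sqrt2$ for very general K3 surfaces of degree 2. Cao [C] proved maximality for all $r$ in degree 4. Another version of [C] concerns complete intersections. Among K3 surfaces these have degree at most 8, and I claim no priority in those degrees.

So in general degree the known threshold grows linearly with $L^2$. To my knowledge, irrational one-point constants were known for K3 surfaces of only finitely many degrees.

### New results

Throughout, $(X,L)$ is a very general point of the irreducible moduli space $\mathcal F_{2d}$ of primitively polarized K3 surfaces with $L^2=2d$. In particular $\operatorname{Pic}X=\mathbb ZL$.

**Theorem A.** *One has $\varepsilon(L;r)=\sqrt{L^2/r}$ in each of the following cases:*

1. *$r\ge3$, in every degree;*
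2. *$r=2$ and $L^2\notin\{14,22,46\}$;*
3. *$r=1$, and either $4\mid L^2$ or $L^2=6$.*

Thus every real quadratic field is generated by a one-point Seshadri constant on a K3 surface of Picard rank one.

Theorem A follows from a valuative statement of the kind conjectured for the plane in [DHKRS]. For local coordinates $(u,v)$ centred at a point and a real number $s\ge1$, put
$$\operatorname{ord}_s\Big(\sum a_{il}u^iv^l\Big)=\min\{i+sl: a_{il}\ne0\}.$$

**Theorem B.** *Assume one of the following.*

- *(a) $d$ is even and $s\ge1$.*
- *(b) $d$ is odd and $s\ge 2b^2/d$, where $b$ is a positive integer with $2b^2>d$ and $2b\nmid d+1$.*
- *(c) $d=1$ and $s\ge2$; or $d=3$ and $s\in\{1\}\cup[3/2,\infty)$.*

*Then for every $n\geq 1$, at a general point of $X$ and in general coordinates,*
$$\operatorname{ord}_s f\le n\sqrt{sL^2}\qquad\text{for all }0\ne f\in H^0(X,nL).$$

A dimension count shows that the constant $\sqrt{sL^2}$ is optimal. Case (b) includes all $s\ge(1+4/\sqrt{2d})^2$, a threshold which tends to 1.

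**What is not proved.** I do not settle $r=1$ in degrees $L^2\equiv2\pmod4$ with $L^2\ge10$, nor $r=2$ in degrees 14, 22 and 46. The theorems concern very general points, and the infimum $\varepsilon(L)$ over all points can be smaller. Proposition 10 computes it in degrees 14 and 24, the two cases singled out at the end of [GK].

### Method

The proof of Nagata's conjecture in [O1], as explained in [T] and [Br], replaces sections by Laurent polynomials supported in a triangle, and then adjusts the shear of that triangle. I use the same mechanism (Lemma 3). In those papers the triangle comes from the normal cone of an ample curve $C$, which forces $r\ge C^2$.

Here the triangle has a different source. Theta functions on an abelian surface degenerate to polynomials supported in a parallelogram. The *even* theta functions, which are the sections on the Kummer surface, can be pushed into the half of the parallelogram cut off by a diagonal. This half is a thin triangle, and its shear is a free modulus of the abelian surface. This proves (a). For (b), the same triangles appear in the normal cone of a fibre of type $I_0^*$ on a suitable elliptic K3 surface.

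Quotients were used in a different way by Laface and Ugaglia [LU] to obtain the first irrational one-point Seshadri constants.

## 2. Generic orders of vanishing

Let $U\neq0$ be a finite-dimensional space of holomorphic sections of a line bundle on a connected two-dimensional complex manifold. Define
$$\mu_s(U)=\min_{(x;u,v)}\ \max_{0\ne f\in U}\operatorname{ord}_sf,$$
where the minimum runs over all points $x$ and all coordinates centred at $x$. On a normal surface we use the smooth locus.

The inner maximum is at most $\alpha$ exactly when $U$ injects into the space of Taylor coefficients $a_{il}$ with $i+sl\le\alpha$. This is a rank condition on a finite jet of $(x;u,v)$. If it holds for one jet, it holds for a dense open set of jets.

Consequently $\mu_s$ is unchanged by restricting to a connected open set, by pulling back along a generically locally biholomorphic map, and by multiplying $U$ by a nonzero function. Passing to a subspace does not increase it. Theorem B says that $\mu_s(H^0(X,nL))\le n\sqrt{2ds}$.

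Let $U_\epsilon$ and $U$ be spaces of functions on a fixed domain. Write $U_\epsilon\rightsquigarrow U$ if every sequence of nonzero $f_\epsilon\in U_\epsilon$ with $\epsilon\to0$ has a subsequence which, after multiplication by constants, converges locally uniformly to a nonzero element of $U$. This holds, for example, if bases of the $U_\epsilon$ converge to linearly independent elements of $U$.

**Lemma 1.** *If $U_\epsilon\rightsquigarrow U$, then $\mu_s(U_\epsilon)\le\mu_s(U)$ for all small $\epsilon$.*

*Proof.* Fix a point and coordinates computing $\alpha=\mu_s(U)$. A limit of functions with $\operatorname{ord}_s>\alpha$ at this point again has $\operatorname{ord}_s>\alpha$. So it cannot be a nonzero element of $U$. ∎

**Lemma 2.** *Fix $d$ and $s$. Suppose that for every sufficiently divisible $n$ there is a K3 surface $X_0$, possibly depending on $n$, with a primitive nef line bundle $L_0$ such that*
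$$L_0^2=2d,\qquad \mu_s(H^0(X_0,nL_0))\le n\sqrt{2ds}.$$
*Then the conclusion of Theorem B holds for $(d,s)$.*

*Proof.* Since $L_0$ is nef and big, $nL_0$ has no higher cohomology. Its sections therefore extend to all small deformations of $(X_0,L_0)$, and by Lemma 1 these deformations satisfy the same bound. A very general one has Picard rank one and is a point of $\mathcal F_{2d}$ (see [H, Ch. 6]).

The bound is a Zariski open condition on the irreducible variety $\mathcal F_{2d}$. Hence a very general $(X,L)$ satisfies it for all sufficiently divisible $n$. Taking powers of sections gives it for all $n$. ∎

The condition $\mu_s\le\alpha$ depends only on the finite set $\{(i,l):i+sl\le\alpha\}$. There are countably many such sets, so one very general $(X,L)$ works for all the stated $s$ at once.

For a bounded set $\Delta\subset\mathbb R^2$, let $U_\Delta$ be the span of the monomials $z^kw^j$ with $(k,j)\in\Delta\cap\mathbb Z^2$.

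**Lemma 3.** *Let $\Delta$ be a triangle with a side of length $N$ on a line $j=j_0$, and with opposite vertex on a line $j=j_0\pm W$. Put $\nu=N/W$, and let $\sigma$ and $\sigma-\nu$ be the slopes $dk/dj$ of the other two sides. If $s\ge\nu$ and $\sqrt{s\nu}-\sigma\in\mathbb Z$, then*
$$\mu_s(U_\Delta)\le\sqrt{sNW}.$$

*Proof.* A substitution $w\mapsto z^mw$ adds the integer $m$ to the slopes. So we may assume $\sigma=\sqrt{s\nu}\ge\nu$. Both slopes are then nonnegative, and the projection of $\Delta$ to the $k$-axis has length $\alpha=\sigma W=\sqrt{sNW}$.

The area of $\Delta$ is $NW/2$, so its longest slice $k=\text{const}$ has length $NW/\alpha=\alpha/s$. Since $\Delta$ is a triangle, for $0\le l\le\alpha/s$ the values of $k$ whose slice has length at least $l$ form an interval of length $\alpha-sl$.

Recall that a nonzero Laurent polynomial in one variable, with exponents in an interval of length $x$, vanishes at 1 to order at most $x$.

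Let $0\ne f=\sum_kz^kf_k(w)\in U_\Delta$, and let $l$ be the least order of an $f_k$ at $w=1$. The coefficient of $(w-1)^l$ in $f$ is a nonzero Laurent polynomial in $z$. It involves only exponents $k$ whose slice has length at least $l$. So it vanishes at $z=1$ to some order $i\le\alpha-sl$. Hence $\operatorname{ord}_sf\le i+sl\le\alpha$ in the coordinates $(z-1,w-1)$. ∎

## 3. Even theta functions degenerate to a triangle

Fix positive integers $N,J$, a real number $\lambda$, and $0<q<1$. Let $\Theta(N,J,\lambda,q)$ be the space of functions on $(\mathbb C^*)^2$ of the form
$$\sum_{k\in\mathbb Z,\ |j|\le J}c_{k,j}\,q^{(k-\lambda j)^2/N}z^kw^j,\qquad c_{k+N,j}=c_{k,j}=c_{-k,-j}.$$

**Proposition 4.** *Put $\nu=N/(2J)$. Suppose that $s\ge\nu$, and that $\sqrt{s\nu}\equiv\lambda+\theta\nu \pmod{\mathbb Z}$ for some $\theta\in(0,1)$. Then for all small $q$,*
$$\mu_s(\Theta(N,J,\lambda,q))\le\sqrt{2sNJ}.$$

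*Proof.* Let $\Gamma$ be the group generated by $(k,j)\mapsto(k+N,j)$ and $(k,j)\mapsto(-k,-j)$. The space has a basis indexed by the finitely many $\Gamma$-orbits $O$ of lattice points with $|j|\le J$.

Put $B=\theta(1-\theta)\nu$ and substitute
$$z\mapsto q^{-\theta}z,\qquad w\mapsto q^{\theta\lambda-B}w.$$
With $y=k-\lambda j$, the basis element indexed by $O$ becomes
$$\sum_{(k,j)\in O}q^{\phi(k,j)}z^kw^j,\qquad \phi(k,j)=\frac{y^2}{N}-\theta y-Bj.$$

Divide by $q^{\min_O\phi}$ and let $q\to0$. Since $\phi$ grows quadratically on $O$, the series converges locally uniformly to the sum of the monomials at which $\phi|_O$ is minimal. Different orbits are disjoint, so these limits are linearly independent.

If $(k,j)$ minimizes $\phi$ on its orbit, then
$$0\ge\phi(k,j)-\phi(-k,-j)=-2\theta y-2Bj,$$
$$0\ge\phi(k,j)-\phi(N-k,-j)=(1-\theta)(2y-N)-2Bj.$$
Thus $(k,j)$ lies in
$$\Delta=\Big\{-(1-\theta)\nu j\ \le\ k-\lambda j\ \le\ \tfrac N2+\theta\nu j,\quad j\le J\Big\}.$$

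The slice of $\Delta$ at height $j$ has length $N/2+\nu j$. This is $0$ at $j=-J$ and $N$ at $j=J$. So $\Delta$ is a triangle as in Lemma 3, with $W=2J$ and $\sigma=\lambda+\theta\nu$. Lemmas 1 and 3 give the result. ∎

## 4. Degrees divisible by four

We first recall some standard facts on theta functions [BL, Chs. 3 and 8]. Fix $e\ge1$. For $\Omega$ in the Siegel upper half-space of degree 2, the torus
$$A_\Omega=\mathbb C^2/\big(\mathbb Z^2+\Omega(\mathbb Z\times e\mathbb Z)\big)$$
carries a symmetric ample line bundle $M$ of type $(1,e)$. Up to sign, its Riemann form is
$$\langle\Omega l+m,\Omega l'+m'\rangle=l\cdot m'-l'\cdot m.$$
In exponential coordinates $(z,w)$, the sections of $M^N$ are the series
$$\sum_{m=(k,j)\in\mathbb Z^2}c_m\exp(\pi i\,m^T\Omega m/N)\,z^kw^j,\tag{1}$$
where $c$ is periodic modulo $N\mathbb Z\times Ne\mathbb Z$.

The involution $-1$ acts trivially on the fibres of $M^{\otimes 2}$ at its fixed points. So $M^{\otimes2}$ descends to $A_\Omega/\pm1$. Let $\bar L$ be the pullback of this bundle to the smooth Kummer surface $K_\Omega$. Then $\bar L$ is nef, $\bar L^2=4e$, and $H^0(K_\Omega,n\bar L)$ consists of the series (1) with $N=2n$ and $c_{-m}=c_m$.

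The class $\bar L$ is primitive. Since the Siegel space is connected, it suffices to check this for diagonal $\Omega$. In that case $A_\Omega=E\times E'$ with $M\cdot E=1$, and the curve $E/\pm1$ has $\bar L$-degree 1.

*Proof of Theorem B(a).* Write $d=2e$, and fix $s\ge1$ and $n$. Put $N=2n$ and $J=ne$. Then
$$\nu=\frac N{2J}=\frac1e\le s,\qquad 2NJ=2dn^2.$$
Choose $\lambda=\sqrt{s\nu}-\nu/2$. Proposition 4, with $\theta=1/2$, gives a $q$ such that
$$\mu_s(\Theta(N,J,\lambda,q))\le n\sqrt{2ds}.$$

For $0<t<1$, define a purely imaginary period matrix $\Omega_t$ by
$$\exp(\pi i\,m^T\Omega_tm)=q^{(k-\lambda j)^2}\,t^{j^2}.$$
Then $H^0(K_{\Omega_t},n\bar L)$ has the basis
$$\sum_{(k,j)\in O}q^{(k-\lambda j)^2/N}\,t^{j^2/N}z^kw^j,$$
where $O$ runs over the orbits in $\mathbb Z^2$ of the group generated by $\Gamma$ and $(k,j)\mapsto(k,j+2J)$.

Let $j_O\le J$ be the least value of $|j|$ on $O$. Divide the basis element by $t^{j_O^2/N}$ and let $t\to0$. The limit is the corresponding sum over the $\Gamma$-stable set $\{(k,j)\in O:|j|=j_O\}$, so it lies in $\Theta(N,J,\lambda,q)$. These limits are nonzero and have disjoint supports.

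Lemma 1 now gives $\mu_s(H^0(K_{\Omega_t},n\bar L))\le n\sqrt{2ds}$ for small $t$. Lemma 2 finishes the proof. ∎

## 5. Degrees congruent to 2 modulo 4

Let $d=2e-1$, and let $b$ be a positive integer with $2b\nmid d+1$. Write an elliptic fibre of type $I_0^*$ as $F=2R_0+R_1+\dots+R_4$. Its *associated elliptic curve* is the double cover of $R_0$ branched at the four points $R_0\cap R_i$.

**Lemma 5.** *Let $E$ be any elliptic curve. There is an elliptic K3 surface $X_0$ with an $I_0^*$ fibre $F$ whose associated elliptic curve is arbitrarily close to $E$, and a line bundle $L_0$, such that $L_0,R_0,\dots,R_4$ is a basis of $\operatorname{Pic}X_0$ and*
$$L_0^2=2d,\qquad L_0\cdot R_0=b,\qquad L_0\cdot R_i=0\quad(1\le i\le4).$$

*Proof.* Write $E=\mathbb C/(\mathbb Z+\omega\mathbb Z)$ and take
$$\Omega=\begin{pmatrix}\omega/b&1/b\\1/b&\sqrt{-1}\end{pmatrix}.$$
The lattice of $A=A_\Omega$ meets $\mathbb C\times0$ in the span of $(1,0)$ and $(\omega,0)=\Omega(b,0)-(0,1)$. Thus $E\subset A$ and $M\cdot E=b$.

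The map $A\to A/E$ induces an elliptic fibration on $K_\Omega$ with four $I_0^*$ fibres. Their central curves have $\bar L$-degree $b$, and their other components have $\bar L$-degree 0. Let $F$ be the fibre coming from $E$. Let $R_0'$ and $R_0''$ be the central curves of two other such fibres, and let $R'$ be a reduced component of the fibre containing $R_0'$. Then $L_0=\bar L-R'$ has the required intersection numbers.

We claim that $S=\langle L_0,R_0,\dots,R_4\rangle$ is primitive in $H^2(K_\Omega,\mathbb Z)$. Suppose that $xL_0+\sum y_iR_i$ is integral, with rational coefficients. The class $R_0''-R_0'$ is orthogonal to all $R_i$, and its product with $L_0$ is $b-(b-1)=1$. So $x\in\mathbb Z$, and $\sum y_iR_i$ is integral.

Modulo $\mathbb QF$, the class $\sum y_iR_i$ is a vector of even norm in the dual of the root lattice $D_4$. The nontrivial cosets of $D_4$ in its dual consist of vectors of odd norm, so this vector lies in $D_4$. The fibre class of an elliptic K3 surface is primitive, so the claim follows.

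Now deform $K_\Omega$ slightly, keeping $S$ algebraic. By the local Torelli theorem, a very general such deformation has Picard lattice $S$. The curves $R_i$ deform with it, since $H^1(\mathcal O(R_i))=0$. The nef isotropic divisor $2R_0+\sum R_i$ is again an $I_0^*$ fibre, and the four points on $R_0$ move continuously. ∎

**Lemma 6.** *On $X_0$, the class $G=L_0-\frac d{2b}F$ is nef. Hence $L_0$ is nef, and a nonzero section of $nL_0$ vanishes along $R_0$ to order at most $nd/b$.*

*Proof.* We have $G^2=0$ and $G\cdot F=2b>0$. It therefore suffices to show that $G\cdot\delta\ge0$ for every smooth rational curve $\delta=xL_0+\sum_{i=0}^4y_iR_i$.

Since $\delta\cdot F=2bx$, we have $x\ge0$. If $x=0$, then $\delta$ lies in a fibre. It is not orthogonal to all the $R_i$, because $\delta^2\neq0$. So it is one of the $R_i$, and $G\cdot\delta\ge0$.

Suppose that $x>0$ and that $G\cdot\delta=dx+by_0$ is negative. The equation $\delta^2=-2$ reads
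$$x(dx+by_0)=\sum_{i=1}^4\Big(y_i-\frac{y_0}2\Big)^2-1.$$
The left side is a negative integer, so the sum on the right vanishes. Thus $y_0$ is even, $x=1$, and $d+by_0=-1$. This contradicts $2b\nmid d+1$.

Finally, if $nL_0-jR_0$ is effective, then $0\le G\cdot(nL_0-jR_0)=nd-jb$. ∎

*Proof of Theorem B(b).* Let $n$ be divisible by $2b$. Put $N=2nb$ and $J=nd/(2b)$, so that
$$\nu=\frac N{2J}=\frac{2b^2}d>1,\qquad 2NJ=2dn^2.$$
For an elliptic curve $E$ with quotient map $\rho:E\to E/\pm1=\mathbb P^1$, consider the following space of sections on $E\times\mathbb C$:
$$V(E)=\bigoplus_{j=0}^{2J}H^0\big(E,\rho^*\mathcal O(nb)\big)^{(-1)^j}\,t^j.$$
The superscript denotes the eigenspace of the involution. We first bound $\mu_s(V(E))$, and then degenerate $H^0(X_0,nL_0)$ to $V(E)$.

*Step 1.* Take $E_q=\mathbb C^*/q^{2\mathbb Z}$. The bundle $\rho^*\mathcal O(1)$ is the square of the theta bundle. So the sections of $\rho^*\mathcal O(nb)$ are the series $\sum c_kq^{k^2/N}z^k$ with $c_{k+N}=c_k$, and the involution acts by $z\mapsto1/z$.

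Substitute $t=(w-1)/(w+1)$ and multiply by $(w+1)^{2J}w^{-J}$. This identifies polynomials in $t$ of degree at most $2J$ with Laurent polynomials in $w$ with exponents in $[-J,J]$. It turns $t\mapsto-t$ into $w\mapsto1/w$. Hence it identifies $V(E_q)$ with $\Theta(N,J,0,q)$.

Because $\nu>1$, every real number is congruent modulo $\mathbb Z$ to some $\theta\nu$ with $0<\theta<1$. So Proposition 4 applies to any $s\ge\nu$. It gives
$$\mu_s(V(E))\le n\sqrt{2ds}\tag{2}$$
for $E=E_q$ with $q$ small. The space $V(E)$ varies continuously with $E$, so by Lemma 1 the bound (2) holds for all $E$ near this $E_q$. By Lemma 5 we may choose $(X_0,L_0)$ whose associated elliptic curve $E$ satisfies (2).

*Step 2.* A neighbourhood of an $I_0^*$ fibre is the minimal resolution of a quotient $\mathcal E/\iota$ [BHPV, V.10]. Here $\mathcal E$ is a smooth family of elliptic curves over a disc with coordinate $t$, and its central fibre is $E$. The involution $\iota$ covers $t\mapsto-t$ and acts on $E$ as $-1$. The exceptional curves are $R_1,\dots,R_4$.

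Since $L_0$ has degree zero on these four curves, it descends to $\mathcal E/\iota$. Its pullback to $\mathcal E$ restricts equivariantly to $\rho^*\mathcal O(b)$ on $E$.

A nonzero section of $nL_0$ therefore pulls back to an invariant section with leading term $t^j\varphi$, where $\varphi\in H^0(E,\rho^*\mathcal O(nb))^{(-1)^j}$. The quotient map is étale outside four points, so $j$ is the order of the section along $R_0$. Lemma 6 gives $j\le2J$.

Choose a basis $f_i$ of $H^0(X_0,nL_0)$ with linearly independent leading terms $t^{j_i}\varphi_i$. In local coordinates $(\zeta,t)$ on $\mathcal E$ and a local trivialization,
$$\epsilon^{-j_i}f_i(\zeta,\epsilon t)\longrightarrow t^{j_i}\varphi_i(\zeta)\in V(E)\qquad(\epsilon\to0).$$
Lemma 1 and (2) give $\mu_s(H^0(X_0,nL_0))\le n\sqrt{2ds}$. Since $L_0$ is primitive and nef, Lemma 2 applies. ∎

## 6. Degrees 2 and 6

The next lemma is a valuative form of Bruce's theorem [Br, Theorem A]. We need it on singular surfaces, so we give a proof.

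**Lemma 7.** *Let $D$ be an ample $\mathbb Q$-Cartier Weil divisor on a normal projective surface $Y$. Let $C\in|cD|$ be an integral curve with $\nu=C^2>1$. Suppose that $C$ has an ordinary node at a smooth point $p$ of $Y$ which is not a base point of $|cD|$. Then*
$$\mu_s(H^0(Y,nD))\le n\sqrt{sD^2}\qquad\text{for all }s\ge\nu\text{ and all }n\geq0.$$

*Proof.* The case $n=0$ is trivial, so let $n\ge1$. Let $g$ define $C$, and choose $g'\in H^0(cD)$ with $g'(p)\ne0$. Choose a trivialization and coordinates at $p$ in which $g'=1$ and $g=uv$.

For $0\le j\le n/c$, let $W_j\subset H^0((n-jc)D)$ be a complement to the multiples of $g$. The decomposition
$$H^0(nD)=\bigoplus_j(g-\epsilon g')^jW_j$$
holds for $\epsilon=0$, and hence for small $\epsilon>0$. A nonzero element of $W_j$ does not vanish identically on $C$. So its orders $a$ and $a'$ on the branches $v=0$ and $u=0$ satisfy
$$a+a'\le\delta_j:=(n-jc)D\cdot C=(n/c-j)\nu.$$

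Choose $\theta\in(0,1)$ with $\theta\nu\equiv\sqrt{s\nu}\pmod{\mathbb Z}$, and choose $K>\delta_0$. Substitute
$$u=\epsilon^\theta z,\qquad v=\epsilon^{1-\theta}z^{-1}(1+\epsilon^Kw).$$
Then $g-\epsilon g'=\epsilon^{K+1}w$.

Consider a sequence of nonzero $f_\epsilon\in W_j$. After scaling and passing to a subsequence, it converges to a nonzero element of $W_j$, with branch orders $a,a'$. After the substitution,
$$f_\epsilon=\sum_{k\in\mathbb Z}A_k(\epsilon)z^k+O(\epsilon^K).$$
Cauchy's estimates give a constant $\kappa$ such that, for all $k\ge0$,
$$|A_k|\le\kappa^{k+1}\epsilon^{\theta k},\qquad|A_{-k}|\le\kappa^{k+1}\epsilon^{(1-\theta)k}.$$
The coefficients $A_a$ and $A_{-a'}$ have exact orders $\epsilon^{\theta a}$ and $\epsilon^{(1-\theta)a'}$. Moreover
$$\min\{\theta a,(1-\theta)a'\}\le\theta(1-\theta)(a+a')\le\theta(1-\theta)\delta_j<K.$$
So a subsequence of $f_\epsilon/\max_k|A_k|$ converges to a nonzero Laurent polynomial in $z$ alone, with exponents in $[-\theta\delta_j,(1-\theta)\delta_j]$.

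Different summands $j$ contribute different powers of $w$, so their limits cannot cancel. Hence the substituted spaces satisfy $H^0(nD)\rightsquigarrow U_\Delta$, where
$$\Delta=\{j\ge0,\ -\theta\delta_j\le k\le(1-\theta)\delta_j\}.$$
This triangle has $W=n/c$, $N=\nu W$ and $\sigma=\theta\nu$, so $NW=n^2D^2$. Apply Lemmas 1 and 3. ∎

*Proof of Theorem B(c).* For $d=1$, apply Lemma 7 to a smooth double plane and the preimage of a general tangent line to the branch sextic. Here $\nu=2$. Conclude by Lemma 2.

For $d=3$ we use quasi-smooth sextics in $\mathbb P(1,1,2,2)$, with coordinates $x,t,\xi_1,\xi_2$. Such a sextic is a K3 surface with three nodes. On its resolution, $\mathcal O(2)$ is a nef line bundle of square 6, and is therefore primitive. By Lemma 2 it suffices to bound $\mu_s(H^0(\mathcal O(2n)))$ on one such sextic for each $n$.

*The case $s\ge3/2$.* Let $P_0(\xi_0,\xi_1,\xi_2)$ be an irreducible nodal cubic transverse to the line $\xi_0=0$. For a general form $h$ of weighted degree 5, the sextic $P_0(x^2,\xi_1,\xi_2)+th=0$ is quasi-smooth. This follows from Bertini's theorem and the fact that $h$ is nonzero at the node.

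The curve $t=0$ is the nodal cubic. It lies in $|\mathcal O(1)|$, it has square $3/2$, and $x\neq0$ at its node. Lemma 7 applies.

*The case $s=1$.* We use Rollenske's cyclic cover argument [R]. Let $P$ be a smooth cubic transverse to $\xi_0=0$, and put
$$Y=\{y^2=P(x^2,\xi_1,\xi_2)\}\subset\mathbb P(1,2,2,3),\qquad D=\mathcal O(1),\qquad D^2=\tfrac12.$$
This is the double plane branched along $\xi_0P=0$. The preimage of a general tangent line to $P=0$ is an integral nodal curve in $|2D|$, of square 2. Lemma 7 gives
$$\mu_3(H^0(Y,mD))\le m\sqrt{3/2}.\tag{3}$$

The valuation $\operatorname{ord}_3$ depends only on the curvilinear scheme with ideal $(u^3,v)$. These schemes form an irreducible variety of dimension 4.

In the chart $x=1$, the surface $Y$ lies in $\mathbb A^3$. Its plane sections $y=\ell(1,\xi_1,\xi_2)$, with $\ell$ linear and with a marked point $p$, also form a family of dimension 4. If $p$ is not a flex, the length-three subscheme of the section at $p$ spans the plane. So the map from pairs $(\ell,p)$ to curvilinear schemes is generically injective, and hence dominant.

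Given $n$, we may therefore choose $(\ell,p)$ general so that the bound (3) is achieved at $p$ for $m=2n,\,2n-1,\,2n-2$, in coordinates $(u,v)$ with $v=y-x\ell(x^2,\xi_1,\xi_2)$.

The triple cover $t^3=v$ of $Y$ is the sextic
$$\big(t^3+x\ell(x^2,\xi_1,\xi_2)\big)^2=P(x^2,\xi_1,\xi_2)$$
in $\mathbb P(1,1,2,2)$. It is quasi-smooth for $\ell=0$, and hence for general $\ell$. At the point above $p$ it has local coordinates $(u,t)$.

A nonzero section of $\mathcal O(2n)$ has the form $f=f_0+tf_1+t^2f_2$ with $f_i\in H^0(Y,(2n-i)D)$. The three summands involve different exponents of $t$ modulo 3. Therefore
$$\operatorname{mult}f=\min_{f_i\ne0}\big(i+\operatorname{ord}_3f_i\big)\le\max_{0\le i\le2}\big(i+(2n-i)\sqrt{3/2}\big)=n\sqrt6.\qquad∎$$

## 7. Seshadri constants

The passage from valuations to points is standard; compare [C, §3].

**Lemma 8.** *If the conclusion of Theorem B holds for an integer $s=r$, then $\varepsilon(L;r)=\sqrt{L^2/r}$.*

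*Proof.* Let $m>n\sqrt{L^2/r}$. Elements of the ideal $(u^r,v)^m$ have $\operatorname{ord}_r\ge rm>n\sqrt{rL^2}$. So in general coordinates this ideal contains no nonzero section of $nL$.

The ideals $\big(\prod_{i=1}^r(u-i\epsilon),v\big)^m$ form a flat family. For $\epsilon\ne0$ they define $r$ distinct points of multiplicity $m$. By semicontinuity, no curve in $|nL|$ has multiplicity at least $m$ at each of $r$ general points.

Now let $C\in|nL|$ have multiplicities $m_1,\dots,m_r$ at very general points. Since the points are very general, $|nL|$ also contains a curve with at least any given cyclic permutation of these multiplicities. The sum of these $r$ curves lies in $|rnL|$ and has multiplicity at least $\sum m_i$ at each point. Thus $\sum m_i\le rn\sqrt{L^2/r}$, which gives $L\cdot C\ge\sqrt{L^2/r}\,\sum m_i$. ∎

*Proof of Theorem A.* By Lemma 8, the assertions for even $d$ follow from Theorem B(a), and those for $d=1,3$ follow from Theorem B(c). It remains to choose $b$ in Theorem B(b) for odd $d\ge5$. Put $e=(d+1)/2$. The condition $2b\nmid d+1$ means $b\nmid e$.

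Let $b_0$ be the least integer greater than $\sqrt{d/2}$. Since $b_0(b_0+1)>e$, one of the coprime integers $b_0,b_0+1$ does not divide $e$. For that choice of $b$,
$$1<\frac{2b^2}d\le\Big(1+\frac4{\sqrt{2d}}\Big)^2.$$
The right side is less than 2 for $d\ge47$.

For odd $d$ with $5\le d\le45$, the integer $b=\lfloor\sqrt d\rfloor$ satisfies $1<2b^2/d\le2$. It divides $e$ only for $d=7,11,23,29$. In those four cases use the following values instead.

| $d$ | 7 | 11 | 23 | 29 |
|---|---|---|---|---|
| $b$ | 3 | 4 | 5 | 4 |
| $2b^2/d$ | 18/7 | 32/11 | 50/23 | 32/29 |

Thus Theorem B covers all $s\ge3$ in every degree, and all $s\ge2$ unless $d\in\{7,11,23\}$. ∎

Zahariuc [Z] proved the De Volder–Laface conjecture for the primitive system $|L|$. For arbitrary multiples of $L$, Theorem A determines the dimensions of almost all homogeneous systems.

**Corollary 9.** *In the cases of Theorem A, consider the curves in $|nL|$ with multiplicity at least $m$ at each of $r$ general points. There are none if $m>n\sqrt{L^2/r}$. The conditions imposed are independent if $m+1<n\sqrt{L^2/r}$.*

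*Proof.* The first statement was shown in the proof of Lemma 8. For the second, blow up $r$ very general points. The canonical divisor is the total exceptional divisor $E$, and $nL-(m+1)E$ is nef and big by Theorem A. Kawamata–Viehweg vanishing gives $H^1(nL-mE)=0$, and this vanishing is an open condition on the points. ∎

Finally, very general points cannot be replaced by arbitrary ones. By [GK], the global constants of very general K3 surfaces of degrees 6 and 8 are $2$ and $8/3$. By Theorem A, their values at a very general point are $\sqrt6$ and $\sqrt8$. The two further degrees proposed in [GK, §4] can be settled directly.

**Proposition 10.** *Let $X$ be any K3 surface with $\operatorname{Pic}X=\mathbb ZL$ and $L$ ample. If $L^2=14$, then $\varepsilon(L)=7/2$. If $L^2=24$, then $\varepsilon(L)=24/5$.*

*Proof.* Put $m=4$ or $m=5$ respectively. The bundle $\mathcal P$ of $(m-1)$-jets of $L$ has rank $R=\binom{m+1}2=h^0(L)+1$. Its graded pieces are $\operatorname{Sym}^i\Omega_X\otimes L$ for $0\le i<m$. Since $c_1(X)=0$ and $c_2(X)=24$,
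$$c_2(\mathcal P)=\binom R2L^2+24\sum_{i<m}\binom{i+2}3>0.$$
If $H^0(L)\otimes\mathcal O_X\to\mathcal P$ were injective on every fibre, its cokernel would be a line bundle, and $c_2(\mathcal P)$ would vanish. So some curve in $|L|$ has a point of multiplicity at least $m$. Hence $\varepsilon(L)\le L^2/m$.

An integral curve in $|nL|$ with a smaller ratio would have a point of multiplicity $\mu\ge mn+1$. Adjunction would then give
$$n^2L^2\ge\mu(\mu-1)-2\ge m^2n^2+mn-2.$$
This is impossible because $L^2<m^2$. ∎
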